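\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
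\DeclareMathOperator{\vol}{vol}

\title[On the finite topology problem for Ricci-flat manifolds]{On the finite topology problem for Ricci-flat manifolds with quadratic curvature decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Sha and Shen asked whether non-negative Ricci curvature and a quadratically decaying lower bound for the sectional curvature force finite
topological type. The known counterexamples are not Einstein, and for Ricci-flat four-manifolds with quadratic curvature decay finiteness has
been conjectured. We show that it fails for Ricci-flat metrics in every dimension $n\ge5$: there is a complete, simply connected Ricci-flat
$n$-manifold with quadratic curvature decay and infinite second Betti number. The proof rests on a quantitative form of Weinstein's
uniqueness argument, static solitons with infinitely many poles, and a degree argument. It also yields asymptotically flat Ricci-flat
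manifolds with arbitrarily large second Betti number.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
Abresch proved that a complete Riemannian manifold has finite topological type if its sectional curvature is bounded below by
$-C\fr^{-2-\varepsilon}$, where $\fr$ is the distance from a point \cite{Abresch}. The scale-invariant rate $\fr^{-2}$ has by itself no topological
consequences, since every non-compact manifold carries a complete metric whose curvature decays at that rate \cite{LottShen}. Sha and Shen
obtained finiteness at the rate $\fr^{-2}$ from $\Ric\ge0$ and additional hypotheses on the volume, and asked whether these hypotheses can be
dropped \cite{ShaShen}. Jiang and Yang showed that they cannot, by examples of positive Ricci curvature \cite{JiangYang}. Such examples are
assembled from pieces, which is possible for a curvature inequality but not for the Einstein equation. In the Ricci-flat case the known
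results point towards finiteness. It holds when the volume growth is Euclidean and $\int|\Rm|^{n/2}<\infty$, since the manifold is then ALE
\cite{BKN}. It holds for hyperk\"ahler $4$-manifolds with quadratic curvature decay, by the classification of their ends due to Sun and Zhang
\cite{SunZhang}. It has been conjectured for all Ricci-flat $4$-manifolds with quadratic curvature decay; see \cite[\S1]{ADN} and the reference
given there, and \cite{Ends} for recent work on the ends of these manifolds. To our knowledge, no Ricci-flat manifold with quadratic curvature
decay and infinite topological type has been found in any dimension. We construct one in each dimension from five on.

Let us fix the terms. A manifold has \emph{finite topological type} if it is homeomorphic to the interior of a compact manifold with boundary; its
homology is then finitely generated. A complete metric has \emph{quadratic curvature decay} if $|\Rm|=O(\fr^{-2})$. We call a Ricci-flat
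$n$-manifold \emph{toric} if a torus of dimension $d=n-2$ acts on it effectively, isometrically and with connected stabilisers. In our examples the
orbit space is a half-plane. Its boundary is divided by \emph{turning points} into \emph{rods}, and over each rod one circle of the torus,
generated by the \emph{rod vector}, collapses (\S\ref{subsec:rods}).

\begin{mainthm}[Quadratic decay does not imply finite topology]\label{thm:A}
For every $n\ge5$ there is a complete, simply connected Ricci-flat $n$-manifold $(M,g)$ with quadratic curvature decay such that $H_2(M;\Z)$ has
infinite rank.
\end{mainthm}
Theorem~\ref{thm:full}, which opens \S\ref{sec:proof}, is a more precise version, with explicit rod vectors.

Several further properties come out of the construction. The metrics are toric and have holonomy $SO(n)$. The volume of the ball of radius $s$ is
comparable to $s^4$, so that $\int_M|\Rm|^{n/2}<\infty$; hence the volume hypothesis of \cite{BKN} cannot be omitted even if only finite topological
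type is asked for. The asymptotic cone is not unique, and it need not be a metric cone. If the construction is stopped after finitely many turning
points, it gives manifolds with a flat model at infinity and any prescribed second Betti number. In dimension five the model can be taken to be
$(\R^4\times\R)/\Z$, as for the Euclidean Myers--Perry metrics \cite{MP}, with any $b_2\ge2$ (Corollary~\ref{cor:AF}). This is a five-dimensional
counterpart of the counterexamples of Li and Sun to Riemannian black hole uniqueness \cite{LiSun}.

The dimension enters through the lattice. A torus of rank two is smoothly filled in at a turning point only if the two adjacent rod vectors form a
basis of its lattice. In rank at least three they need only be part of a basis, and this leaves room for rod vectors that grow very fast
(Lemma~\ref{lem:vectors}, Remark~\ref{rem:four}). The same flexibility is familiar from $3$-Sasakian geometry \cite{BGMR}. We make no claim about
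dimension four.

Complete Ricci-flat manifolds of infinite topological type have been known since the hyperk\"ahler $4$-manifolds of Anderson, Kronheimer and LeBrun
\cite{AKL}, studied further in \cite{Goto,Hattori}. By \cite{SunZhang} their curvature does not decay quadratically. Khuri, Reiris, Weinstein and
Yamada found toric examples in all dimensions \cite{KRWY}; these are periodic, so their curvature does not decay at all. The existence of singular
harmonic maps with prescribed rods goes back to Weinstein \cite{Weinstein90,Weinstein96}, and was extended to tori of any rank in \cite{KKRW}. In
general the resulting metrics have conical singularities. Li and Sun removed these in dimension four, for certain finite rod structures, by a degree
argument in the lengths of the rods \cite{LiSun}, and our use of the lengths as unknowns follows them.

Our starting point is the proof by Andersson, Dahl and Nilsson that toric gravitational instantons are solitons \cite{ADN}. They work with harmonic
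maps that have arbitrary cone angles, compare them with an explicit soliton family by Weinstein's uniqueness argument, reach the prescribed rod data by
a degree argument, and impose the lattice last. They also use poles that are far from all the others. We keep this scheme, with infinitely many poles,
each far from the preceding ones. Their closed formula in Hankel determinants concerns tori of rank two. In its place we use the closed formula for the
static solitons, and we measure the deviation from it by the uniqueness argument itself.

The proof thus has three parts. The first is uniqueness. The distance between two maps into the space of inner products is subharmonic up to their
tension fields, so an approximate solution stays within a Newton potential of the exact one (Lemma~\ref{lem:uniq}). Viewed as a Hermitian--Einstein
metric, the exact solution is smooth across the axis, and the bound on the distance controls all its derivatives (Proposition~\ref{prop:exist}).

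The second part provides the approximate solutions. A static soliton with turning points $w_1\ll w_2\ll\cdots$ looks like a five-dimensional
Schwarzschild metric, times a flat factor, at each of the scales $w_k$. Its rod vectors point in only three directions and have increasing lengths, so no
lattice makes it smooth. We tilt them slightly, one scale at a time, into lattice vectors. The errors are summable, and all bounds are independent of the
scale (Lemma~\ref{lem:model}).

The third part is surjectivity. The metric is smooth if one real number vanishes at each turning point. These numbers are controlled by the distance
estimate alone, and Schauder's form of the degree argument makes all of them vanish at once (Proposition~\ref{prop:surj}). The uniform bounds of the
second part then give the curvature decay.

In \S\ref{sec:toric} we describe toric Ricci-flat metrics near the axis. The three parts occupy \S\S\ref{sec:uniq}, \ref{sec:static}
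and~\ref{sec:surj}, and they are put together in \S\ref{sec:proof}. The five-dimensional case is spelled out in \S\ref{sec:examples}.

\section{Toric Ricci-flat metrics}\label{sec:toric}
Here we recall the reduction to a harmonic map, define regularity along the axis, and show that smoothness of the metric is one condition per turning
point (Lemma~\ref{lem:axis}).

\subsection{The harmonic map}\label{subsec:WP}
Let $d\ge3$, $\ft=\R^d$, $\Lambda=\Z^d$ and $T=\ft/2\pi\Lambda$. Let $\Hb=\{(\rho,z):\rho\ge0\}$, with interior $\Hb^\circ$, and put $R=\sqrt{\rho^2+z^2}$.
Functions on $\Hb$ are identified with axisymmetric functions on $\R^3$, and $\Delta$, $\nabla$ and $\dv$ refer to $\R^3$.

The space $\mathcal P$ of inner products on $\ft$, with the metric $\tr(G^{-1}dG)^2$, is complete, simply connected and non-positively curved. Its distance
function is invariant under changes of basis, and
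\begin{equation}\label{eq:dist}
e^{-\dist(G,G')}\,G'\le G\le e^{\dist(G,G')}\,G' .
\end{equation}
The same statements hold for Hermitian inner products on $\ft\otimes\C$. For a map $G\colon\Hb^\circ\to\mathcal P$ put $J=G^{-1}dG$ and
$\tau(G)=\dv(G^{-1}\nabla G)$. The tension field of $G$ is $G\tau(G)$, its norm is $|\tau(G)|=(\tr\tau(G)^2)^{1/2}$, and $G$ is \emph{harmonic} if
$\tau(G)=0$. If $G$ is harmonic and $\det G=c\rho^2$ with a constant $c$, then the system
\begin{equation}\label{eq:nu}
\partial_z\nu=\frac\rho4\tr(J_\rho J_z),\qquad \partial_\rho\nu=-\frac1{2\rho}+\frac\rho8\tr(J_\rho^2-J_z^2)
\end{equation}
has a solution $\nu$, unique up to a constant, and
\begin{equation}\label{eq:WP}
g=G_{ij}\,d\phi^id\phi^j+\hat g,\qquad \hat g=e^{2\nu}(d\rho^2+dz^2),
\end{equation}
is a Ricci-flat metric on $\Hb^\circ\times T$ \cite{Harmark}. The components of $\Ric_g=0$ along $\Hb^\circ$ read
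\begin{equation}\label{eq:base}
\Ric_{\hat g}=\operatorname{Hess}_{\hat g}\log\rho+\tfrac14\tr(J\otimes J).
\end{equation}

\subsection{Rod structures and regular maps}\label{subsec:rods}
A \emph{rod structure} consists of turning points $w_0<w_1<\cdots$ on the axis $\{\rho=0\}$, finite in number or tending to infinity, and a rod vector
$v_k\in\Lambda$ for each of the rods $I_{-1}=(-\infty,w_0)$, $I_k=(w_k,w_{k+1})$. If there is a last turning point $w_K$, we put $w_{K+1}=\infty$. We
require that any two consecutive rod vectors be part of a basis of $\Lambda$. The \emph{manifold of the rod structure}, $M$, is obtained from
$\Hb\times T$ by collapsing the circle generated by $v_k$ over the closure of $I_k$, for each $k$. We write $r_k$ for the distance from $(0,w_k)$ in $\Hb$.

\emph{Charts.} A \emph{chart} of type $p\in\{0,1,2\}$ and scale $L>0$ consists of coordinates $x=(x_1,x_2)$ on a disc, a half-disc or a quarter-disc in
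$\Hb$, and a basis $(e_1,\dots,e_d)$ of $\ft$, as follows.
\begin{itemize}[leftmargin=*]
\item Type $0$: the disc stays away from the axis, $(\rho,z-z_0)=L(x_1,x_2)$, and the basis is arbitrary.
\item Type $1$: the centre is a point $(0,z_0)$ of a rod $I_k$, $(\rho,z-z_0)=L(x_1,x_2)$, and $e_1=v_k$.
\item Type $2$: the centre is $(0,w_k)$, $z-w_k+i\rho=L(x_1+ix_2)^2$ with $x_1,x_2\ge0$, and $e_1=v_{k-1}$, $e_2=v_k$.
\end{itemize}
A chart contains no turning point except, in type $2$, its centre. So for $i\le p$ the rod with the vector $e_i$ is $\{x_i=0\}$. Put $\xi_i=x_i^2$ for
$i\le p$ and $\xi_i=1$ for $i>p$. A function is called \emph{even} if it is even in each of $x_1,\dots,x_p$. A smooth even function is a smooth function of the
squares of these variables and of the remaining ones \cite{Whitney}.

\begin{definition}[regular maps]\label{def:regular}
A map $G\colon\Hb^\circ\to\mathcal P$ is \emph{regular} if in each chart
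\begin{equation}\label{eq:regular}
G(e_i,e_i)=L\,\xi_ih_{ii},\qquad G(e_i,e_j)=L\,\xi_i\xi_jh_{ij}\quad(i\ne j),
\end{equation}
with smooth even functions $h_{ij}$, and the matrix $N_{ij}=G(e_i,e_j)/(L\sqrt{\xi_i\xi_j})$ is positive definite up to the axis. The \emph{defect} of $G$
at $w_k$ is
\[
\kappa_k(G)=\log\bigl(h_{22}(0)/h_{11}(0)\bigr),
\]
computed in a chart of type $2$ at $w_k$.
\end{definition}
These are the rod and turning-point forms of \cite[\S\S2.2, 3.1]{ADN} for a torus of any rank. Neither regularity nor the defect depends on $L$ or on the
vectors $e_i$ with $i>p$. The form \eqref{eq:regular} in a chart of type $2$ implies the one of type $1$ at the rod points in that chart. Two regular maps have
locally bounded distance, also near the axis, and by \eqref{eq:dist}
\begin{equation}\label{eq:defectdist}
|\kappa_k(G)-\kappa_k(G')|\le2\limsup_{(\rho,z)\to(0,w_k)}\dist(G,G').
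\end{equation}

We shall consider families of charts whose radii in the coordinates $x$ lie between two positive constants, and in which, for type $0$, so does $x_1$. A
family of regular maps, given in such charts, is \emph{bounded} if $N^{-1}$, the $h_{ij}$ and each of their derivatives have uniform bounds. \emph{Smaller}
charts have the same centres, and radii multiplied by a fixed factor less than $1$.

\subsection{The metric near the axis}
\begin{lemma}[the axis]\label{lem:axis}
Let $G$ be regular and harmonic with $\det G=c\rho^2$, and let $\nu$ solve \eqref{eq:nu}. In a chart write $\hat g=Le^{2\sigma}(dx_1^2+dx_2^2)$, so that
$e^{2\nu}=e^{2\sigma}/L$ for $p\le1$ and $e^{2\nu}=e^{2\sigma}/(4r_k)$ for $p=2$.
\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item The function $\sigma$ is smooth and even. For a bounded family of maps, its derivatives of positive order are uniformly bounded on smaller charts.
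\item The limit $\fc_k^2=\lim_{\rho\to0}\rho^2e^{2\nu}/G(v_k,v_k)$ is a positive constant on $I_k$, and $\fc_{k-1}^2=e^{\kappa_k(G)}\fc_k^2$.
\item If $\fc_k=1$ for all $k$, then $e^{2\sigma}=h_{ii}$ on $\{x_i=0\}$ for $i\le p$, and $g$ extends to a smooth metric on $M$. For a bounded family in
which $\sigma$ is also bounded, $|\Rm_g|\le C/L$ over smaller charts.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The equations for $\sigma$.} Completing squares in \eqref{eq:regular}, in the order $1,\dots,d$, gives
\[
G=L\sum_i\xi_ia_i\Bigl(d\phi^i+\sum_{j>i}\xi_jc_{ij}\,d\phi^j\Bigr)^2 .
\]
Here $a_i>0$ and $c_{ij}$ are smooth and even, since each Schur complement has again the form \eqref{eq:regular}, and $a_1=h_{11}$. With the unipotent
matrix $B$ given by $B_{ij}=\xi_jc_{ij}$ for $i<j$,
\[
\tr(J\otimes J)=\sum_i(d\log\xi_ia_i)^2+2\sum_{i<j}\frac{\xi_ia_i}{\xi_ja_j}\bigl((dB)B^{-1}\bigr)_{ij}^2 .
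\]
In the second sum a denominator can vanish only for $p=2$ and $(i,j)=(1,2)$. In that case $((dB)B^{-1})_{12}=d(x_2^2c_{12})$ is divisible by $x_2$. Therefore
\[
\tfrac14\tr(J\otimes J)=\sum_{i\le p}\Bigl((d\log x_i)^2+d\log x_i\,d\log a_i\Bigr)+\mathcal S ,
\]
where $\mathcal S$ is a smooth symmetric tensor, invariant under $x_i\mapsto-x_i$ for $i\le p$. For $p\ge1$, $\rho$ is a constant multiple of
$\prod_{i\le p}x_i$. With $\partial=\frac12(\partial_1-i\partial_2)$, the trace-free part and the trace of \eqref{eq:base} then become
\begin{align}
2\,\partial\sigma\,\partial\log\rho&=\sum_{i\le p}\partial\log x_i\,\partial\log a_i+\mathcal S(\partial,\partial),\label{eq:sig1}\\
-2(\partial_1^2+\partial_2^2)\sigma&=\sum_{i\le p}x_i^{-1}\partial_i\log a_i+\mathcal S_{11}+\mathcal S_{22}.\label{eq:sig2}
\end{align}

(i) For $p=0$ the claim follows from \eqref{eq:nu}. For $p=1$, \eqref{eq:sig1} says
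\begin{equation}\label{eq:sigrod}
\partial\bigl(\sigma-\tfrac12\log h_{11}\bigr)=x_1\,\mathcal S(\partial,\partial).
\end{equation}
So $\sigma$ is smooth and even, with the stated bounds. For $p=2$ we have $|\partial\log\rho|=|x|/(2x_1x_2)$, so \eqref{eq:sig1} bounds $|d\sigma|$. By the
case $p=1$, the even extension of $\sigma$ is smooth away from $x=0$. It is Lipschitz, so it solves \eqref{eq:sig2} weakly across $x=0$. The right side of
\eqref{eq:sig2} is smooth, and elliptic regularity gives the claim.

(ii) In charts of both types, the limit at a point of $\{x_i=0\}$ is $e^{2\sigma}/h_{ii}$. It is locally constant along the rod by \eqref{eq:sigrod}. At the
centre of a chart of type $2$, continuity gives $\fc_{k-1}^2h_{11}(0)=e^{2\sigma(0)}=\fc_k^2h_{22}(0)$.

(iii) The first claim was just shown. For $i\le p$ put $X_i=x_ie^{\sqrt{-1}\phi^i}$. The forms $x_i\,dx_i$ and $x_i^2\,d\phi^i$ are smooth in $X_i\in\C$, and
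\begin{equation}\label{eq:cart}
e^{2\sigma}dx_i^2+x_i^2h_{ii}(d\phi^i)^2=h_{ii}\,|dX_i|^2+\frac{e^{2\sigma}-h_{ii}}{x_i^2}\,(x_i\,dx_i)^2 ,
\end{equation}
where the quotient is smooth and even. So the coefficients of $g/L$ are smooth in the coordinates $X_i$ ($i\le p$), $x_i$ ($p<i\le2$) and $\phi^i$ ($i>p$). In
the coframe $(dx_1,dx_2,\sqrt{\xi_i}\,d\phi^i)$, which is orthonormal for the Euclidean metric of these coordinates, $g/L$ has the matrix
$e^{2\sigma}\mathrm{Id}\oplus N$. Hence it is positive definite. If $(e_i)$ is a basis of $\Lambda$, the coordinates are those of $M$, and $g$ is smooth. For an
arbitrary basis they are still local coordinates. In a bounded family with bounded $\sigma$, the coefficients of $g/L$, their derivatives and the inverse matrix
are then bounded, and so is the curvature of $g/L$.
\end{proof}

\begin{lemma}[topology]\label{lem:top}
If the rod vectors generate $\Lambda$, then $M$ is simply connected, and $H_2(M;\Z)$ is isomorphic to the kernel of the map $\bigoplus_k\Z\to\Lambda$,
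$(a_k)\mapsto\sum a_kv_k$.
\end{lemma}
\begin{proof}
Let $M^\circ=\Hb^\circ\times T$. Its complement consists of one connected co-oriented submanifold of codimension $2$ over each rod, and of submanifolds of
codimension $4$. So $\pi_1(M^\circ)=\Lambda$ maps onto $\pi_1(M)$, and $H_2(M,M^\circ)$ is free on the normal discs over the rods. The boundaries of these discs
represent the $v_k$, so $\pi_1(M)=0$. The group $H_2(M^\circ)=\bigwedge^2\Lambda$ is generated by the tori $v_k\wedge e$, $e\in\Lambda$. Such a torus bounds in $M$:
move the $k$-th disc around the circle of $e$. The exact sequence of the pair $(M,M^\circ)$ gives the result.
\end{proof}

\section{Uniqueness and regular harmonic maps}\label{sec:uniq}
In this section an approximate solution is corrected to a regular harmonic map, with an explicit bound for the correction (Proposition~\ref{prop:exist}).

\subsection{Uniqueness}
The next lemma is the argument of \cite{Weinstein90,Weinstein96} and \cite[Lemma~3.1]{ADN}, with the tension fields retained.
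\begin{lemma}[comparison]\label{lem:uniq}
Let $B=\{R\le R_0\}$. Let $G_1,G_2$ be smooth maps from $B\cap\{\rho>0\}$ to the real or Hermitian inner products, with bounded distance. Let $U\in C^2(B)$
satisfy $-\Delta U\ge|\tau(G_1)|+|\tau(G_2)|$. If $\dist(G_1,G_2)\le U$ on $\partial B$, then $\dist(G_1,G_2)\le U$ on $B$.
\end{lemma}
\begin{proof}
For $\eta>0$ the function $(\eta^2+\dist^2)^{1/2}$ on the square of the target is smooth, convex, and $1$-Lipschitz in each variable. By the chain rule, its
composition with $(G_1,G_2)$ has Laplacian at least $-|\tau(G_1)|-|\tau(G_2)|$. So
\[
\bigl(\eta^2+\dist(G_1,G_2)^2\bigr)^{1/2}-\eta-U+\eta\log(\rho/R_0)
\]
is subharmonic off the axis. It tends to $-\infty$ at the axis and is non-positive on $\partial B$, so it is non-positive. Let $\eta\to0$.
\end{proof}

\subsection{Hermitian--Einstein metrics}\label{subsec:HE}
The harmonic map equation is a reduction of the anti-self-dual Yang--Mills equation \cite{Witten,Ward}, and turning points can be desingularised on a
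Gibbons--Hawking space, as Kronheimer did for singular monopoles \cite{Kronheimer}. This makes the following two results available. A Hermitian metric $H$ on a
holomorphic bundle over a K\"ahler manifold $(X,\omega)$ is called \emph{Hermitian--Einstein} here if $\tr_\omega F_H=0$, where
$F_H=\bar\partial(H^{-1}\partial H)$ in a holomorphic frame.
\begin{theorem}[Donaldson; Bando--Siu]\label{thm:HE}
\leavevmode
\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item \cite[Thm.~1]{Donaldson} Let $\mathcal E$ be a holomorphic vector bundle over a compact connected K\"ahler manifold with non-empty boundary. Every smooth
Hermitian metric on $\mathcal E$ over the boundary is the boundary value of exactly one smooth Hermitian--Einstein metric.
\item \cite[Prop.~1]{BandoSiu}, \cite[Thm.~C.1]{JW} Let $H$ be a smooth Hermitian--Einstein metric on the trivial bundle over a Euclidean ball in $\C^2$, with
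$A^{-1}\le H\le A$. On a smaller concentric ball, each derivative of $H$ is bounded in terms of its order, $A$, the rank and the two radii.
\end{enumerate}
\end{theorem}

\emph{The equation.} Let $\pi\colon X\to\R^3$ be a Gibbons--Hawking space \cite{GH} whose potential $V$ is either constant or a finite sum $\sum1/(2r_k)$. Take the
complex structure for which $z$ is the moment map of the fibre rotation and $\zeta=\rho e^{i\varphi}$ is holomorphic, $\varphi$ being the angle around the axis. The
fibre rotation and the rotation around the axis generate a two-dimensional abelian group of holomorphic isometries with Lagrangian principal orbits. So $\rho$ and
$z$ Poisson commute. Let $G(\rho,z)$ be a positive Hermitian matrix. Up to constant factors, $\tr_\omega\bar\partial(G^{-1}\partial G)$ is the sum of
$\dv_X(G^{-1}\nabla_XG)=V^{-1}\tau(G)$ and $\{\rho,z\}[J_\rho,J_z]=0$. Hence, off the axis,
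\begin{equation}\label{eq:HE}
\tr_\omega F_G=\text{const}\cdot V^{-1}\tau(G),\qquad\text{const}\ne0 .
\end{equation}

\emph{In a chart.} For $p\le1$ take $V$ constant, so that $X$ is flat, with the coordinate $X_1=\zeta/L$. For $p=2$ take the single centre $w_k$, so that $X=\C^2$,
with coordinates $X_1,X_2$ normalised by $|X_i|=x_i$. Let $H$ be the matrix of $G/L$ in the frame
\begin{equation}\label{eq:frame}
e_1/X_1,\ \dots,\ e_p/X_p,\ e_{p+1},\ \dots,\ e_d ,
\end{equation}
which is holomorphic off the axis. If $G$ is regular, then $H$ is smooth and positive definite across the axis: its diagonal entries are the $h_{ii}$, and the others
are the $h_{ij}$ multiplied by one factor $X_l$ or $\bar X_l$ for each $l\in\{i,j\}$ with $l\le p$. Conversely, let $H$ be smooth and positive definite, with $G$
real. On the slice where the $X_i$ are real we have $H=N$. For $i\le p$ and $j\ne i$, the entry $N_{ij}$ is odd in $x_i$, and the other entries are even in $x_i$.
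Dividing by the $x_i$ gives \eqref{eq:regular}, and bounds for the derivatives of $H$ give bounds for those of the $h_{ij}$. By \eqref{eq:HE}, $G$ is harmonic exactly
when $H$ is Hermitian--Einstein for the flat metric. So Theorem~\ref{thm:HE}(ii) has the following consequence.
\begin{corollary}\label{cor:bounds}
A family of regular harmonic maps for which $N$ and $N^{-1}$ are uniformly bounded is bounded on smaller charts.
\end{corollary}

\subsection{Existence}
\begin{proposition}[correcting a model]\label{prop:exist}
Let $G^\sharp$ be regular, with $\log(\det G^\sharp/\rho^2)$ bounded. Let $U\ge0$ be a $C^2$ function on $\R^3$ with $-\Delta U\ge|\tau(G^\sharp)|$ and $U\to0$ at
infinity. Then there is exactly one regular harmonic map $G$ with $\dist(G,G^\sharp)\le U$, and $\det G=c\rho^2$ for a constant $c$.
\end{proposition}
\begin{proof}
\emph{On a ball.} Let $B=\{R\le R_0\}$ contain $w_0$ and have no turning point on its boundary. Let $X$ be the Gibbons--Hawking space whose centres are the turning
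points in $B$. Over $B$, the preimages of the closed rods are smooth complex curves, along which $\zeta$ vanishes to first order. Let $\mathcal E$ be the sheaf of
meromorphic $\ft\otimes\C$-valued functions whose only poles are simple poles along these curves, with polar part in $\C v_k$ along the curve over $I_k$.

Near a rod point, \eqref{eq:frame} is a holomorphic frame of $\mathcal E$. Near a centre, $X$ has smooth equivariant coordinates $(X_1,X_2)$ in which $\pi$ is the Hopf
map, and an equivariant holomorphic equation of the curve $\{X_i=0\}$ is $X_i$ times a smooth function without zeros. So $\mathcal E$ is a vector bundle, and
\eqref{eq:frame} is a smooth frame of it. By \S\ref{subsec:HE}, $G^\sharp$ is a smooth Hermitian metric on $\mathcal E$.

Theorem~\ref{thm:HE}(i) gives a Hermitian--Einstein metric $G_B$ over $\pi^{-1}(B)$ with the boundary values of $G^\sharp$. By uniqueness it is invariant under the
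$2$-torus acting on $X$. In the constant frame it is therefore a function of $(\rho,z)$, and it is harmonic by \eqref{eq:HE}. Its distance from $G^\sharp$ is bounded,
since both are smooth metrics on $\mathcal E$. Lemma~\ref{lem:uniq}, applied to $G_B$ and its complex conjugate with the zero function, shows that $G_B$ is real. So
$G_B$ is regular. Applied to $G_B$ and $G^\sharp$, the lemma gives $\dist(G_B,G^\sharp)\le U$.

\emph{The limit.} By \eqref{eq:dist} and Corollary~\ref{cor:bounds}, the maps $G_B$ are bounded in each fixed chart as $R_0\to\infty$. A subsequence converges to a
regular harmonic map $G$ with $\dist(G,G^\sharp)\le U$. Two such maps agree, by Lemma~\ref{lem:uniq} on large balls with small constant functions. Finally,
$\log(\det G/\rho^2)$ is bounded, smooth and harmonic off the axis. It extends harmonically to $\R^3$, so it is constant.
\end{proof}

\section{The static solitons and the model maps}\label{sec:static}
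We now choose the rod vectors and build a family of approximate solutions out of static solitons. From here on, $q\ge64$ is large, and $C$ denotes constants that
depend only on $d$. We write $a\asymp b$ if $C^{-1}b\le a\le Cb$.

\subsection{The rod vectors}
Put $\ell_j=1$ for $j\le1$, and let $v_{2-d},\dots,v_0,v_1$ be the standard basis of $\Lambda$. For $k=0,1,2,\dots$ choose successively any integer $m_k$ with
\begin{equation}\label{eq:rec}
m_k\ge q^{k+1}\ell_{k+1},\qquad\text{and put}\qquad \ell_{k+2}=m_k\ell_k,\qquad v_{k+2}=m_kv_k+v_{k+2-d}.
\end{equation}
The sequence $\ell_k$ is non-decreasing. Let $u_k=v_k/\ell_k$, and let $|\cdot|$ be the standard norm on $\ft$.
\begin{lemma}[the rod vectors]\label{lem:vectors}
Any $d$ consecutive vectors $v_k$ form a basis of $\Lambda$, and
\begin{equation}\label{eq:tilt}
|u_{k+1}-u_{k-1}|\le2q^{-k}/\ell_{k-1}\qquad(k\ge1).
\end{equation}
\end{lemma}
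\begin{proof}
The list $v_{k+3-d},\dots,v_{k+2}$ arises from $v_{k+2-d},\dots,v_{k+1}$ by adding $m_kv_k$ to the first vector and moving it to the end. Since $d\ge3$, $v_k$ is one
of the other vectors of the list, so a basis goes to a basis. Next, $u_{k+2}-u_k=(\ell_{k+2-d}/\ell_{k+2})\,u_{k+2-d}$, and
$\ell_{k+2-d}/\ell_{k+2}\le\ell_{k+1}/(m_k\ell_k)\le q^{-k-1}/\ell_k$. By induction $|u_j|\le1+2\sum_{k\ge1}q^{-k}\le2$ for all $j$, and \eqref{eq:tilt} follows.
\end{proof}
Fix $K\in\{d-2,d-1,\dots\}\cup\{\infty\}$. The rod vectors will be the $v_k$ with $-1\le k\le K$. Turning points have the indices $0\le k\le K$; indices are always
finite, also when $K=\infty$. The vectors $v_j$ with $j\le-2$, which occur only for $d\ge4$, are not rod vectors.

\subsection{The static solitons}
The parameter space is the cube $Y=\prod_{0\le k\le K}[-1,1]$ with the product topology. For $y\in Y$ put $y_{-1}=0$ and
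\begin{equation}\label{eq:w}
\alpha_k=\frac{e^{y_k}}{\ell_k^2},\qquad w_0=0,\qquad w_k=\frac1{2\alpha_{k-1}\alpha_k}\quad(k\ge1).
\end{equation}
Then $w_1\asymp1$, and
\begin{equation}\label{eq:sep}
w_k/w_{k+1}\le e^2m_{k-1}^{-2}\le q^{-k}\qquad(k\ge1).
\end{equation}
Let $\mu_k=r_k-(z-w_k)$ be the soliton pole at $w_k$. It vanishes on the axis above $w_k$, its logarithm is harmonic off the axis, and $\mu_0(R+z)=\rho^2$. Put
\begin{equation}\label{eq:D}
E_k=\prod_{0<j<k}\Bigl(\frac{\mu_j}{\mu_0}\Bigr)^{(-1)^{j-k}}\prod_{k<j\le K}\Bigl(\frac{\mu_j}{2w_j}\Bigr)^{(-1)^{j-k}},\qquad D_k=\alpha_k\mu_kE_k .
\end{equation}
We have
\[
\Bigl|\frac{\mu_j}{2w_j}-1\Bigr|\le\frac R{w_j},\qquad \log\frac{\mu_j}{\mu_0}=\int_0^{w_j}\frac{dw}{\sqrt{\rho^2+(z-w)^2}} .
\]
So by \eqref{eq:sep} the products converge, locally uniformly off the axis and uniformly in $y$. Moreover, on $\{2w_{k-1}\le R\le\frac34w_{k+1}\}$ the function
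$\log E_k$ is harmonic, also across the axis, and
\begin{equation}\label{eq:E}
|\log E_k|\le C\Bigl(\frac{w_{k-1}}R+\frac R{w_{k+1}}\Bigr).
\end{equation}
For $k\le1$ the lower bound on $R$ and the first term are to be omitted.

Cancelling factors in \eqref{eq:D} gives $E_kE_{k+1}=2w_{k+1}\mu_0/(\mu_k\mu_{k+1})$, and so, by \eqref{eq:w},
\begin{equation}\label{eq:DD}
D_kD_{k+1}=\mu_0 .
\end{equation}
In particular $D_k$ depends only on the parity of $k$, and we use this to define it for all $k$. The matrix $\diag(1,\dots,1,R+z,D_0,D_1)$ is harmonic and has
determinant $\rho^2$. It is a generalised Weyl solution \cite{ER}, with alternating poles as in the static seed of \cite[\S4.2]{ADN}.

\subsection{The model maps}
Fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ with $\chi=0$ on $[0,2]$ and $\chi=1$ on $[3,\infty)$. For $i=0,1$ put
\[
f_i=u_i+\sum_{1\le k\le K,\ k\not\equiv i\bmod2}\chi(R/w_k)\,(u_{k+1}-u_{k-1}),
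\]
and read the index of $f$ modulo $2$. By \eqref{eq:tilt}, $|f_i-u_i|\le4/q$. For $k\ge1$, on $\{w_k/16\le R\le w_{k+1}/2\}$,
\begin{equation}\label{eq:f}
f_k=u_k,\qquad f_{k-1}=u_{k-1}+\chi(R/w_k)\,(u_{k+1}-u_{k-1}).
\end{equation}
\begin{definition}[the model map]
The \emph{model map} $G^\sharp_y$ is the inner product for which $v_{2-d},\dots,v_{-2},v_{-1},f_0,f_1$ are orthogonal, with the squared lengths
$1,\dots,1,R+z,D_0,D_1$.
\end{definition}

\emph{The atlas.} At $w_0$ we take the chart $\{R<w_1/2\}$ with $L=w_1$, and at $w_k$, $k\ge1$, the chart $\{r_k<w_k/2\}$ with $L=w_k$. Let $r_*=\min_kr_k$. A point
outside the corresponding charts of half the radius has $R\ge w_1/8$ and $r_k\ge w_k/8$ for all $k\ge1$; hence $r_*\ge R/9$. To such a point, with
$w_k/8\le R<w_{k+1}/8$, we assign a chart \emph{of index $k$}:
\begin{itemize}[leftmargin=*]
\item if $\rho\le R/100$, the half-disc of radius $R/40$ around the nearest point of the axis;
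\item otherwise, the disc of radius $R/200$ around the point.
\end{itemize}
Here $R$ is the value at the given point. We take $L=w_k$ if $R\le4w_k$, and $L=R$ otherwise. The chart at $w_k$ is also said to have the index $k$. A chart of index
$k\ge1$ with $L=w_k$ is called \emph{inner}, and the other charts are \emph{outer}. The basis of a chart of index $k$ consists of
\[
\sqrt L\,v_j\ \ (j\le-2),\qquad v_{-1},\qquad v_k,\qquad e_*=\begin{cases}v_{k-1}&\text{(inner)},\\ \sqrt{L\alpha_k}\,u_{k+1}&\text{(outer)},\end{cases}
\]
reordered so that the vectors of the rods in the chart come first. The charts of half the radius cover $\Hb$, and $L\asymp1+R$ on each chart.

\begin{lemma}[uniform bounds for the model]\label{lem:model}
Let $q$ be large, depending only on $d$.
\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item The map $G^\sharp_y$ is regular for the turning points \eqref{eq:w} and the rod vectors $v_k$, and $\det G^\sharp_y\asymp\rho^2$. It is bounded in the charts of
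the atlas, with bounds that do not depend on $q$, $(m_k)$, $K$ or $y$.
\item The tension vanishes outside the annuli $\{2w_k\le R\le3w_k\}$, $k\ge1$, and on the $k$-th annulus $|\tau(G^\sharp_y)|\le Cq^{-k}w_k^{-2}$.
\item The defects are $\kappa_k(G^\sharp_y)=y_k-y_{k-1}+2\log E_k(0,w_k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The defining basis of $G^\sharp_y$ is within $4/q$ of the standard basis, which gives the claim on the determinant. Consider a chart of index $k$. Let $\mathcal D$ be
the harmonic map which is diagonal in its basis, before the reordering, with
\begin{equation}\label{eq:calD}
\frac{\mathcal D}L=\diag\Bigl(1,\dots,1,\ \frac{R+z}L,\ e^{y_k}E_k\frac{\mu_k}L,\ \frac\gamma{E_k}\frac{\mu_0}{\mu_k}\Bigr).
\end{equation}
Here $\gamma=2e^{y_{k-1}}$ for an inner chart and $\gamma=1$ for an outer one. By \eqref{eq:w}, \eqref{eq:DD} and \eqref{eq:f}, $G^\sharp_y=\mathcal D$ in an outer
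chart. In an inner chart, $G^\sharp_y$ has the diagonal matrix \eqref{eq:calD} after $e_*$ is replaced by $e_*+\chi b$, where $\chi=\chi(R/w_k)$ and
$b=\ell_{k-1}(u_{k+1}-u_{k-1})$.

\emph{The diagonal map.} By \eqref{eq:E} and the interior estimates for harmonic functions, $\log E_k$ and its derivatives are bounded in the chart. The functions
$(R+z)/L$, $\mu_k/L$ and $\mu_0/\mu_k$ depend only on $(\rho,z)/L$ and on $w_k/L\in[0,1]$. After division by $L$, the charts of types $0$ and $1$ lie in a fixed compact
set and keep a fixed distance from $0$ and $w_k/L$. On such a set the three functions are smooth and positive, except along the parts $\{z<0\}$, $\{z>w_k\}$ and
$\{0<z<w_k\}$ of the axis, respectively. Along its part, each is $x_1^2$ times a smooth positive function, since $\mu_j(r_j+z-w_j)=\rho^2$. In the chart at $w_k$,
\begin{equation}\label{eq:corner}
\mu_k=2Lx_2^2,\qquad \frac{\mu_0}{\mu_k}=\frac{2L}{R+z}\,x_1^2\quad(k\ge1),\qquad R+z=2Lx_1^2\quad(k=0).
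\end{equation}
So $\mathcal D$ is regular in every chart, and bounded by compactness.

\emph{The tilt.} Let the chart be inner. By \eqref{eq:tilt}, $|b|\le2q^{-k}$. The basis of the chart is obtained from a basis within $4/q$ of the standard one by
multiplying its vectors by $\sqrt L$, $1$, $\ell_k$ and $\ell_{k-1}$. These factors are bounded below, so the components $b^i$ of $b$ satisfy $|b^i|\le Cq^{-k}$. In the
dual coordinates,
\[
G^\sharp_y=\sum_i\mathcal D_{ii}\Bigl(d\phi^i-\frac{\chi\,b^i}{1+\chi\,b^*}\,d\phi^*\Bigr)^2 .
\]
A chart on which $\chi$ is not identically zero has type $0$ or $1$ and does not meet $I_{k-1}$. So $e_*$ is not its rod vector, and $\mathcal D_{**}\asymp L$. The
formula then shows that $G^\sharp_y$ has the form \eqref{eq:regular}, and that its coefficients $h_{ij}$ differ from those of $\mathcal D$ by $O(q^{-k})$, together with
each derivative. This proves (i).

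(ii) Outside the annuli, $G^\sharp_y$ is diagonal in a locally constant basis, so it is harmonic. In a chart that meets the $k$-th annulus, the Hermitian metric $H$ of
$G^\sharp_y$ is within $Cq^{-k}$ in $C^2$ of the Hermitian--Einstein metric given by $\mathcal D$. By \eqref{eq:HE} and scaling, $|\tau(G^\sharp_y)|\le Cq^{-k}L^{-2}$.

(iii) For $k\ge1$ we have $R+z=2L$ at $(0,w_k)$, so \eqref{eq:calD} and \eqref{eq:corner} give $h_{11}(0)=2e^{y_{k-1}}/E_k$ and $h_{22}(0)=2e^{y_k}E_k$. For $k=0$ they
give $h_{11}(0)=2$ and $h_{22}(0)=2e^{y_0}$, and $E_0(0,0)=1$.
\end{proof}

\section{Surjectivity}\label{sec:surj}
The aim of this section is to prescribe all the defects simultaneously. Put
\begin{equation}\label{eq:U}
U_y=C_1\sum_{1\le j\le K}q^{-j}\bigl(1+R^2/w_j^2\bigr)^{-1/2}.
\end{equation}
We have $-\Delta(1+R^2/w^2)^{-1/2}=3w^{-2}(1+R^2/w^2)^{-5/2}$. So by Lemma~\ref{lem:model}(ii), $-\Delta U_y\ge|\tau(G^\sharp_y)|$ for a constant $C_1$ that depends only
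on $d$. Also $U_y\le C/q$, and $U_y\to0$ at infinity. Proposition~\ref{prop:exist} gives a unique regular harmonic map $G_y$ with
\begin{equation}\label{eq:close}
\dist(G_y,G^\sharp_y)\le U_y ,
\end{equation}
and $\det G_y=c\rho^2$ with $c\asymp1$. By Lemma~\ref{lem:model}(i) and Corollary~\ref{cor:bounds}, the maps $G_y$ are uniformly bounded on smaller charts of the atlas.
Define $\varepsilon_k(y)$ by
\[
\kappa_k(G_y)=y_k-y_{k-1}+\varepsilon_k(y).
\]

\begin{lemma}[the errors]\label{lem:errors}
Each $\varepsilon_k$ is continuous on $Y$, and $\sum_k|\varepsilon_k(y)|\le C/q$.
\end{lemma}
\begin{proof}
By \eqref{eq:defectdist}, \eqref{eq:close} and Lemma~\ref{lem:model}(iii), $|\varepsilon_k|\le2U_y(0,w_k)+2|\log E_k(0,w_k)|$. By \eqref{eq:sep} and \eqref{eq:E}, the
second terms sum to at most $C/q$. For the first terms,
\[
\sum_kU_y(0,w_k)\le C_1\sum_{j\ge1}q^{-j}\Bigl(j+1+\sum_{k>j}\frac{w_j}{w_k}\Bigr)\le C_1\sum_{j\ge1}q^{-j}(j+2)\le\frac Cq .
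\]

Let $y^{(i)}\to y$ in $Y$. Each turning point converges, $U_{y^{(i)}}\to U_y$, and $G^\sharp_{y^{(i)}}\to G^\sharp_y$ locally uniformly off the axis. Fix a chart of the
atlas of $y$; if it has type $2$, translate it for each $i$ so that its centre is the corresponding turning point of $y^{(i)}$. By Lemma~\ref{lem:model}(i) and
\eqref{eq:close}, the matrices $N$ and $N^{-1}$ of $G_{y^{(i)}}$ are bounded there for large $i$. By Corollary~\ref{cor:bounds}, every subsequence has a further
subsequence along which the coefficients $h_{ij}$ converge smoothly in the smaller charts. The limit is a regular harmonic map for the rod structure of $y$, at distance
at most $U_y$ from $G^\sharp_y$. By uniqueness it is $G_y$. Hence $\kappa_k(G_{y^{(i)}})\to\kappa_k(G_y)$.
\end{proof}

\begin{proposition}[prescribing the defects]\label{prop:surj}
Let $q$ be large, depending only on $d$. For every sequence $(t_k)_{0\le k\le K}$ with $\sum_k|t_k|\le\frac12$ there is $y\in Y$ with $\kappa_k(G_y)=t_k$ for all $k$.
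\end{proposition}
\begin{proof}
By Lemma~\ref{lem:errors} we may assume $\sum_k|\varepsilon_k|\le\frac12$ on $Y$. Then
\[
\Psi(y)_k=\sum_{0\le j\le k}\bigl(t_j-\varepsilon_j(y)\bigr)
\]
defines a continuous map $\Psi\colon Y\to Y$. The cube $Y$ is a compact convex subset of a locally convex space, so $\Psi$ has a fixed point by the Schauder--Tychonoff
theorem. At a fixed point, $y_k-y_{k-1}=t_k-\varepsilon_k(y)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
Theorem~\ref{thm:A} is the case $K=\infty$ of the following statement.
\begin{theorem}[Theorem~\ref{thm:A}, precise form]\label{thm:full}
Let $d\ge3$ and $n=d+2$. There are $q_0$ and $C$, depending only on $d$, with the following property. Let $q\ge q_0$, let the $v_k$ be given by \eqref{eq:rec}, let
$d-2\le K\le\infty$, and let $M$ be the manifold of the rod vectors $v_k$, $-1\le k\le K$. Then $M$ is simply connected, $H_2(M;\Z)$ has rank $K+2-d$, and $M$ carries a
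complete $T$-invariant Ricci-flat metric $g$ with the properties below. Here $\fr$ is the distance from the orbit over $w_0$.
\begin{enumerate}[leftmargin=*,label=\textup{(\alph*)}]
\item $|\Rm_g|\le C(1+\fr)^{-2}$, and $C^{-1}s^4\le\vol\{\fr\le s\}\le Cs^4$ for all $s>0$.
\item The holonomy group of $g$ is $SO(n)$.
\item If $K=\infty$, the asymptotic cone of $M$ is not unique, and one of the asymptotic cones is not a metric cone over its base point.
\item If $K<\infty$, the end of $M$ is identified with that of a flat space $\bigl((\R^4\times\R^{d-2})/\Pi,\,g^\flat\bigr)$, where $\Pi=\Lambda/(\Z v_{-1}+\Z v_K)$, and
$|\nabla^j(g-g^\flat)|=O(\fr^{-2-j})$ for all $j\ge0$.
\end{enumerate}
\end{theorem}
\begin{proof}
The rod vectors include $d$ consecutive ones, so the statements on the topology follow from Lemmas~\ref{lem:vectors} and~\ref{lem:top}.

\emph{The metric.} By Proposition~\ref{prop:surj} there is $y\in Y$ such that all defects of $G=G_y$ vanish. Choose the constant in $\nu$ so that $\fc_{-1}=1$. By
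Lemma~\ref{lem:axis}(ii), $\fc_k=1$ for all $k$. By Lemma~\ref{lem:axis}(iii), \eqref{eq:WP} is a smooth Ricci-flat metric on $M$.

\emph{The conformal factor.} We claim that
\begin{equation}\label{eq:conf}
e^{2\nu}\asymp1/r_*\qquad\text{on }\Hb .
\end{equation}
The map $G$ is uniformly bounded on smaller charts, so $|d\sigma|\le C$ there, by Lemma~\ref{lem:axis}(i). In a chart of type $2$ we have $e^{2\sigma(0)}=h_{11}(0)\asymp1$,
and \eqref{eq:conf} follows on the chart of half the radius. The remaining points lie in $\{r_*\ge R/9\}$, and on this set $|d\nu|\le C/R$ in the Euclidean norm. On
$I_{-1}$, \eqref{eq:close} gives
\[
e^{2\nu}=\lim_{\rho\to0}\frac{G(v_{-1},v_{-1})}{\rho^2}\asymp\lim_{\rho\to0}\frac{R+z}{\rho^2}=\frac1{2R}.
\]
Along a circle $R=\text{const}$, the function $r_*$ does not decrease as one moves towards $I_{-1}$. So this arc stays in $\{r_*\ge R/9\}$, and integrating $d\nu$ along it
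proves \eqref{eq:conf}.

(a) By \eqref{eq:conf}, $\sigma$ is bounded in all smaller charts. Lemma~\ref{lem:axis}(iii) gives
\[
|\Rm_g|\le C/L\le C/(1+R).
\]
The function $\fr$ is the $\hat g$-distance from the origin of $\Hb$. Since $r_*\le R$, \eqref{eq:conf} gives $|d\sqrt R|_{\hat g}\le C$. So $\sqrt R\le C\fr$, and $g$ is
complete, because the sets $\{R\le R_0\}$ are compact in $M$. Conversely, join a point to $I_{-1}$ along its circle, and then to the origin along $I_{-1}$. On the circle
$r_*\ge\rho=R\sin\vartheta$, where $\vartheta$ is the polar angle, and $(\sin\vartheta)^{-1/2}$ is integrable. On $I_{-1}$ we have $r_*=R$. So the path has length at most
$C\sqrt R$. Hence $\fr^2\asymp R$, which proves the curvature bound. The volume of $\{R\le R_0\}$ is $(2\pi)^d\sqrt c\int\rho e^{2\nu}\,d\rho\,dz$. Since
$\rho/R\le\rho/r_*\le1$, it is comparable to $R_0^2$.

(b) By (a), $M$ is not Euclidean space, so it is not flat. Suppose $M=M_1\times M_2$ isometrically, with $M_1$ non-flat and $\dim M_2>0$. The curvature tends to zero at
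infinity, so $M_2$ is compact. Being simply connected, it is non-flat, and then $M_1$ is compact as well. This is absurd, so $M$ is irreducible. By Berger's theorem
\cite[Ch.~10]{Besse}, the holonomy group is $SO(n)$, $SU(n/2)$, $Sp(n/4)$, $G_2$ or $\mathrm{Spin}(7)$.

In the last two cases $T$ preserves the parallel form that defines the structure. At a point over a rod, the stabiliser is a circle which fixes a subspace of codimension
$2$ of the tangent space, and neither $G_2$ nor $\mathrm{Spin}(7)$ contains such a circle. In the cases $SU$ and $Sp$, the torus preserves some parallel K\"ahler form
$\omega$. For $u,v\in\ft$, the value of $\omega$ on the Killing fields of $u$ and $v$ is constant. It is zero if $u$ is a rod vector, and the rod vectors span $\ft$. So the
orbits are isotropic, and $n-2\le n/2$, contrary to $n\ge5$.

(c) We first show that the orbits have diameter $o(\fr)$. Let $w_k/8\le R\le w_{k+1}/8$ with $k$ large. By \eqref{eq:E} and \eqref{eq:DD}, and since
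$\mu_0\le\mu_k\le CR$, we have $D_k\le CR/\ell_k^2$ and $D_{k-1}\le CR/\ell_{k-1}^2$. By \eqref{eq:close} it follows that $|f_i|_G\le C\sqrt R/\ell_{k-1}$ for $i=0,1$, and
that $|u|_G\le C\sqrt R\,|u|$ for all $u\in\ft$. For $0\le j\le k-2$, \eqref{eq:tilt} gives $|u_j-f_j|\le4q^{-j-1}/\ell_j$, and \eqref{eq:rec} gives
$\ell_j/\ell_{k-1}\le q^{-(k-2)}$. Hence
\[
|v_j|_G\le\ell_j\bigl(|f_j|_G+|u_j-f_j|_G\bigr)\le Cq^{-j}\sqrt R .
\]
Thus $v_{k-1-d},\dots,v_{k-2}$ is a basis of $\Lambda$ whose vectors have length $o(\sqrt R)$. So $M$ and $(\Hb,\hat g)$ have the same asymptotic cones.

Now divide $(\rho,z)$ and $\hat g$ by $w_k$, and let $k\to\infty$. The turning point $w_k$ goes to $(0,1)$, the earlier ones tend to the origin, and the later ones to
infinity. By the uniform bounds for $\sigma$, a subsequence of the metrics converges smoothly in the charts that cover $\Hb\setminus\{0\}$. By (a), the set
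$\{R\le\epsilon\}$ has diameter at most $C\sqrt\epsilon$ for each of them. So the limit, completed by the origin as base point, is an asymptotic cone. Away from the base
point it is a smooth surface with boundary and with exactly one corner, the point $(0,1)$. The corner is the only point there whose tangent cone is a quadrant, and its
distance from the base point is positive. So the rescalings of the limit are pairwise non-isometric as pointed spaces, and each of them is an asymptotic cone.

(d) In this part the constants may depend on all the data. Let $G^\flat$ be diagonal in the basis $v_{2-d},\dots,v_{-1},v_K,u_{K+1}$, with the entries
$1,\dots,1,R+z,\,e^{y_K}(R-z),\,1/\alpha_K$. It is regular and harmonic for $R>0$. The function $\nu^\flat=-\frac12\log2R$ solves \eqref{eq:nu} for it, and the limit in
Lemma~\ref{lem:axis}(ii) is $1$ on $I_{-1}$ and $e^{-y_K}$ on $I_K$.

As $R\to\infty$, both $U_y$ and $\log(\mu_KE_K/\mu_0)$ are $O(R^{-1})$. So $\dist(G,G^\flat)=O(R^{-1})$. In the outer charts, the Hermitian metrics of $G$ and $G^\flat$
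have bounded derivatives and solve the same equation $\sum_a\partial_{\bar a}\partial_aH=\sum_a\partial_{\bar a}H\,H^{-1}\partial_aH$. Their difference therefore solves a
linear elliptic system whose coefficients are bounded with all derivatives, and all its derivatives are $O(R^{-1})$. By \eqref{eq:nu} and \eqref{eq:sigrod}, the same holds
for the derivatives of $\sigma-\sigma^\flat$ of positive order. On $I_{-1}$ we have $\nu-\nu^\flat=O(R^{-1})$, and integration along circles extends this to the whole end.
On $I_K$ it gives $y_K=0$, because $\fc_K=1$.

The metric $g^\flat$ built from $(G^\flat,\nu^\flat)$ is then the flat metric of $\R^4\times\R^{d-2}$, in which $v_{-1}$ and $v_K$ rotate the two planes of $\R^4$ and
$\sqrt{2R}$ is the radius of $\R^4$, divided by $\Pi$. By \eqref{eq:cart}, the coefficients of $(g-g^\flat)/L$ and all their derivatives are $O(R^{-1})$ in the charts.
Since $L\asymp R\asymp\fr^2$, this is the stated decay.
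\end{proof}

\section{Examples}\label{sec:examples}
The proofs above do not depend on this section. We take $d=3$, so that $n=5$.

\subsection{The smallest choice}
With equality in \eqref{eq:rec} and an integer $q\ge q_0$, the rod vectors begin with
\[
(1,0,0),\quad(0,1,0),\quad(0,0,1),\quad(1,q,0),\quad(0,1,q^3),\quad(q^6,q^7,1),
\]
and $w_1,w_2,w_3,w_4$ are comparable to $1,q^2,q^8,q^{20}$. For $E_k=1$ and $y=0$, the matrix \eqref{eq:calD} is that of the five-dimensional Euclidean Schwarzschild
metric, whose bolt is the interval $(0,w_k)$. One may therefore picture $M$ as a sequence of ever larger Schwarzschild metrics, each divided by a finite group of increasing
order. Each of them replaces a small neighbourhood of a short closed orbit in the bolt of the next.

\begin{remark}[dimension four]\label{rem:four}
For $d=2$ the recursion \eqref{eq:rec} would give $v_{k+2}=(m_k+1)v_k$, which is not primitive. More generally, in a smooth toric $4$-manifold the vectors $v_{k+2}$ and
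$v_k$ agree up to sign modulo $v_{k+1}$. So $v_{k+2}$ cannot be close to a large multiple of $v_k$ in the way required in Lemma~\ref{lem:model}.
\end{remark}

\subsection{Asymptotically flat manifolds}
\begin{corollary}\label{cor:AF}
For every $b\ge2$ there is a complete, simply connected Ricci-flat $5$-manifold with $b_2=b$ and holonomy $SO(5)$ which is asymptotic, at the rate $\fr^{-2}$, to the
quotient of $\R^4\times\R$ by a screw motion.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:full} with $K=b+1$. We have $\Pi\cong\Z$ if $v_K$ is primitive in $\Lambda/\Z v_{-1}\cong\Z^2$. Let $a$ and $a'$ be the classes of $v_{K-2}$ and
$v_{K-3}$, so that the class of $v_K$ is $m_{K-2}a+a'$. By \eqref{eq:tilt}, $v_{-1},u_{K-3},u_{K-2}$ are close to the standard basis up to order, so $\det(a,a')\ne0$. Only a
prime that divides $\det(a,a')$ can divide $m_{K-2}a+a'$. Such a prime does not divide both $a$ and $a'$, since $v_{K-2}$ and $v_{K-3}$ are part of a basis of $\Lambda$. So it
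excludes at most one residue class of $m_{K-2}$. By the Chinese remainder theorem, $m_{K-2}$ can be chosen in accordance with \eqref{eq:rec} and outside these finitely many
classes.
\end{proof}

\section*{Computation and the use of an AI assistant}
No step relies on machine computation. The arguments and the text were produced by an AI assistant.

\begin{thebibliography}{99}
\bibitem{Abresch} U.~Abresch, \emph{Lower curvature bounds, Toponogov's theorem, and bounded topology}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{18} (1985), 651--670.
\bibitem{AKL} M.~T. Anderson, P.~B. Kronheimer and C.~LeBrun, \emph{Complete Ricci-flat K\"ahler manifolds of infinite topological type}, Comm. Math. Phys. \textbf{125} (1989), 637--642.
\bibitem{ADN} L.~Andersson, M.~Dahl and G.~Nilsson, \emph{On the Geroch conjecture for toric gravitational instantons}, arXiv:2610.41875.
\bibitem{BKN} S.~Bando, A.~Kasue and H.~Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. \textbf{97} (1989), 313--349.
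\bibitem{BandoSiu} S.~Bando and Y.-T. Siu, \emph{Stable sheaves and Einstein--Hermitian metrics}, Geometry and analysis on complex manifolds, World Scientific, 1994, 39--50.
\bibitem{Besse} A.~L. Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem{BGMR} C.~P. Boyer, K.~Galicki, B.~M. Mann and E.~G. Rees, \emph{Compact $3$-Sasakian $7$-manifolds with arbitrary second Betti number}, Invent. Math. \textbf{131} (1998), 321--344.
\bibitem{Donaldson} S.~K. Donaldson, \emph{Boundary value problems for Yang--Mills fields}, J. Geom. Phys. \textbf{8} (1992), 89--122.
\bibitem{ER} R.~Emparan and H.~S. Reall, \emph{Generalized Weyl solutions}, Phys. Rev. D \textbf{65} (2002), 084025.
\bibitem{GH} G.~W. Gibbons and S.~W. Hawking, \emph{Gravitational multi-instantons}, Phys. Lett. B \textbf{78} (1978), 430--432.
\bibitem{Goto} R.~Goto, \emph{On hyper-K\"ahler manifolds of type $A_\infty$}, Geom. Funct. Anal. \textbf{4} (1994), 424--454.
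\bibitem{Harmark} T.~Harmark, \emph{Stationary and axisymmetric solutions of higher-dimensional general relativity}, Phys. Rev. D \textbf{70} (2004), 124002.
\bibitem{Hattori} K.~Hattori, \emph{The volume growth of hyper-K\"ahler manifolds of type $A_\infty$}, J. Geom. Anal. \textbf{21} (2011), 920--949.
\bibitem{JW} A.~Jacob and T.~Walpuski, \emph{Hermitian Yang--Mills metrics on reflexive sheaves over asymptotically cylindrical K\"ahler manifolds}, Comm. Partial Differential Equations \textbf{43} (2018), 1566--1598.
\bibitem{JiangYang} H.~Jiang and Y.-H. Yang, \emph{Manifolds of positive Ricci curvature with quadratically asymptotically nonnegative curvature and infinite topological type}, Comm. Anal. Geom. \textbf{29} (2021).
\bibitem{KKRW} V.~Kakkat, M.~Khuri, J.~Rainone and G.~Weinstein, \emph{The geometry and topology of stationary multiaxisymmetric vacuum black holes in higher dimensions}, Pacific J. Math. \textbf{322} (2023).
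\bibitem{KRWY} M.~Khuri, M.~Reiris, G.~Weinstein and S.~Yamada, \emph{Gravitational solitons and complete Ricci flat Riemannian manifolds of infinite topological type}, Pure Appl. Math. Q. \textbf{20} (2024).
\bibitem{Kronheimer} P.~B. Kronheimer, \emph{Monopoles and Taub--NUT metrics}, M.Sc. thesis, Oxford, 1985.
\bibitem{LiSun} M.~Li and S.~Sun, \emph{Gravitational instantons and harmonic maps}, arXiv:2507.15284.
\bibitem{LottShen} J.~Lott and Z.~Shen, \emph{Manifolds with quadratic curvature decay and slow volume growth}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{33} (2000), 275--290.
\bibitem{MP} R.~C. Myers and M.~J. Perry, \emph{Black holes in higher dimensional space-times}, Ann. Physics \textbf{172} (1986), 304--347.
\bibitem{Ends} \emph{On the structure and asymptotic geometry of gravitational instantons, I}, arXiv:2612.10407.
\bibitem{ShaShen} J.~Sha and Z.~Shen, \emph{Complete manifolds with nonnegative Ricci curvature and quadratically nonnegatively curved infinity}, Amer. J. Math. \textbf{119} (1997), 1399--1404.
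\bibitem{SunZhang} S.~Sun and R.~Zhang, \emph{Collapsing geometry of hyperk\"ahler $4$-manifolds and applications}, Acta Math. \textbf{233} (2024).
\bibitem{Ward} R.~S. Ward, \emph{Stationary axisymmetric space-times: a new approach}, Gen. Relativity Gravitation \textbf{15} (1983), 105--109.
\bibitem{Weinstein90} G.~Weinstein, \emph{On rotating black holes in equilibrium in general relativity}, Comm. Pure Appl. Math. \textbf{43} (1990), 903--948.
\bibitem{Weinstein96} G.~Weinstein, \emph{Harmonic maps with prescribed singularities on unbounded domains}, Amer. J. Math. \textbf{118} (1996), 689--700.
\bibitem{Whitney} H.~Whitney, \emph{Differentiable even functions}, Duke Math. J. \textbf{10} (1943), 159--160.
\bibitem{Witten} L.~Witten, \emph{Static axially symmetric solutions of self-dual $SU(2)$ gauge fields in Euclidean four-dimensional space}, Phys. Rev. D \textbf{19} (1979), 718--720.
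\end{thebibliography}
\end{document}
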